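\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\,\bar{\otimes}\,}
\newcommand{\io}{\iota}
\newcommand{\om}{\omega}
\newcommand{\de}{\Delta}
\newcommand{\deh}{\hat{\Delta}}
\newcommand{\Mh}{\hat{M}}
\newcommand{\ahu}{\hat{A}_{\rm u}}
\newcommand{\cond}{\operatorname{cond}}
\newcommand{\VN}{\mathrm{VN}(G)}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ex}{\mathbb{E}}
\newenvironment{demo}{\medskip\noindent{\bf Proof :}\ }{\hfill\rule{2mm}{2mm}\bigskip\par}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{notation}[definition]{Notation}
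\newtheorem{terminology}[definition]{Terminology}

\begin{document}

\begin{center}
{\LARGE\bf Locally compact quantum groups:\\[1ex] the universal property without the involution}

\bigskip
{\bf Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
\noindent Kustermans showed that every non-degenerate $^*$-representation of the convolution algebra of a locally compact quantum group has a unitary generator. We replace the $^*$-condition by complete boundedness. For an amenable quantum group, we prove that all completely bounded representations are similar to $^*$-representations as soon as the non-degenerate corepresentations of the dual are invertible. This solves the similarity problem of Effros \& Ruan for the Fourier algebra of every locally compact group $G$. We also find the optimal bound. If $G$ is infinite, the worst condition number needed for a non-degenerate representation of completely bounded norm at most $C$ is exactly $C^2$ when $G$ is a QSIN group and exactly $C^3$ when it is not. Finally, we characterize the quantum groups for which all non-degenerate completely contractive representations have a unitary generator, and we show that some quantum groups lack this property.
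\end{abstract}

\section*{Introduction}

The unitary representations of a locally compact group correspond to the non-degenerate $^*$-representations of its group algebra. Kirchberg carried this over to Kac algebras, and J.~Kustermans (\cite{Kus}) to all locally compact quantum groups. The correspondence is the universal property of the C$^*$-algebra $\ahu$, and the universal theory is built on it.

For groups, the involution is largely superfluous. A non-degenerate contractive representation of $L^1(G)$ always preserves it. If $G$ is amenable, the theorem of Day and Dixmier says that a bounded one does so after a similarity. This leads to two questions about a quantum group (see \cite{BY}, \cite{KY}).
\begin{enumerate}
\item Does every non-degenerate completely contractive representation of its $L^1$-algebra have a unitary generator?
\item If the quantum group is amenable, is every completely bounded representation similar to a $^*$-representation?
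\end{enumerate}
The dual of a group $G$ is always amenable, and its $L^1$-algebra is the Fourier algebra $A(G)$. In this case the questions go back to Effros \& Ruan (\cite{ER}). Boundedness alone is not enough, by Choi \& Samei (\cite{CS}). Brannan \& Samei (\cite{BS}) settled the SIN groups, and Brannan, Daws \& Samei (\cite{BDS}) added further cases. Lee, Samei \& Spronk (\cite{LSS}) obtained a similarity bound of degree 2 for QSIN groups and of degree 6 for some others, and suspected that degree 2 holds in general. Even the first question was known only when the identity component of $G$ is amenable (see the introduction of \cite{KY}).

Beyond groups and their duals, the second question has a positive answer for compact Kac algebras (\cite{BDS}) and for amenable discrete Kac algebras (Brannan \& Youn, \cite{BY}). It has a negative answer for $SU_q(2)$, $0<q<1$ (\cite{BY}, \cite{KY}). Khosravi \& Youn (\cite{KY}) recently answered the first question positively for all compact and all discrete quantum groups.

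\medskip

In this paper we transfer the second question from an amenable quantum group to its dual (theorem \ref{dual.thm}). For $A(G)$ the dual is the group $G$ itself, where the resulting condition is trivially satisfied. So both questions have a positive answer for the Fourier algebra of {\em every} locally compact group (theorem \ref{four.thm}).

We then determine the best possible estimate. Let $s_G(C)$ be the supremum, over all non-degenerate representations $\pi$ of $A(G)$ with $\|\pi\|_{cb}\le C$, of the infimum of $\|S\|\,\|S^{-1}\|$ over all $S$ for which $S\pi(\cdot)S^{-1}$ is a $^*$-representation. Theorem \ref{opt.thm} states that, for every infinite $G$ and every $C\ge1$,
$$
s_G(C)=\begin{cases} C^2 & \text{if $G$ is QSIN,}\\ C^3 & \text{otherwise.}\end{cases}
$$
Hence the expected degree 2 fails for every group which is not QSIN, for instance for $SL_2(\mathbb R)$.

For the first question we give a necessary and sufficient condition which is valid for all locally compact quantum groups (theorem \ref{con.thm}). It shows that the answer is negative in general (corollary \ref{con.cor}). We do not settle either question for arbitrary Kac algebras.

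\medskip

Section 1 collects the background. In section 2 we reduce the construction of a unitary generator to an operator inequality, and in section 3 we derive this inequality from the dual. Section 4 treats the contractive case. The upper bounds for Fourier algebras are proven in section 5 and the matching lower bounds in section 6.

\section*{Notations and conventions}

Closed linear spans are denoted by $[\,\cdot\,]$, identity maps by $\io$ and the flip on a tensor square of algebras by $\chi$. Inner products are linear in the first variable, and $\om_v=\langle\,\cdot\,v,v\rangle$. We use the leg numbering notation throughout.

Let $M$, $N$ be von Neumann algebras and $m$ a state on $M$, not necessarily normal. The slice map $m\ot\io:M\ovt N\to N$ is defined by $\theta((m\ot\io)(X))=m((\io\ot\theta)(X))$ for $\theta\in N_*$. It is a unital positive $N$-bimodule map, and it commutes with normal $^*$-homomorphisms applied to the second leg.

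The predual $M_*$ carries the operator space structure for which $CB(M_*,B(K))=M\ovt B(K)$ isometrically. Our reference for operator spaces is \cite{Pis2}.

\section{Quantum groups and their corepresentations}

We fix a locally compact quantum group $(M,\de)$ in von Neumann algebraic form, acting on the GNS-space $H$ of its left Haar weight. Let $W\in M\ovt\Mh$ be its multiplicative unitary, $(\Mh,\deh)$ its dual and $R$ its unitary antipode. We need the following facts from \cite{KV1} and \cite{KV2}.
\begin{itemize}
\item $\de(x)=W^*(1\ot x)W$ for $x\in M$, and $\chi\deh(y)=W(y\ot1)W^*$ for $y\in\Mh$.
\item $(\de\ot\io)(W)=W_{13}W_{23}$ and $(\io\ot\chi\deh)(W)=W_{12}W_{13}$.
\item The slices $(\om\ot\io)(W)$, $\om\in M_*$, are $\sigma$-weakly dense in $\Mh$.
\item $R$ is a $^*$-antiautomorphism of $M$ and $\chi(R\ot R)\de=\de R$.
\item If $\de(x)=1\ot x$, then $x$ is a scalar.
\end{itemize}
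An invariant mean is a state $m$ on $M$ such that $m((\om\ot\io)\de(x))=m((\io\ot\om)\de(x))=\om(1)m(x)$ for all $x\in M$ and $\om\in M_*$. If one exists, $(M,\de)$ is called amenable.

We write $L^1$ for $M_*$ with the product $\om\theta=(\om\ot\theta)\de$. The antipode induces an involution $\om\mapsto\om^*$ on a dense subalgebra $L^1_*$, whose enveloping C$^*$-algebra is $\ahu$. A representation of $L^1$ is called a $^*$-representation if its restriction to $L^1_*$ is one.

\begin{terminology}\rm
A corepresentation on a Hilbert space $K$ is any $V\in M\ovt B(K)$ such that $(\de\ot\io)(V)=V_{13}V_{23}$. We do not assume that $V$ is invertible. Put
$$\pi_V(\om)=(\om\ot\io)(V) \qquad\text{and}\qquad K_V=[\,\pi_V(L^1)K\,].$$
We call $V$ the generator of $\pi_V$, and we call both non-degenerate if $K_V=K$.
\end{terminology}

The maps $\pi_V$ are exactly the completely bounded representations of $L^1$, and $\|\pi_V\|_{cb}=\|V\|$.

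\begin{theorem}[Kustermans \cite{Kus}]\label{kus.thm}
The non-degenerate $^*$-representations of $L^1_*$, and hence those of $\ahu$, are given exactly by the maps $\pi_U$ with $U$ a unitary corepresentation.
\end{theorem}

\begin{notation}\rm
Let $\cond(V)\in[1,\infty]$ be the infimum of $\|S\|\,\|S^{-1}\|$ over all invertible $S\in B(K)$ for which $(1\ot S)V(1\ot S^{-1})$ is unitary. For $C\ge1$, put
$$s(C)=\sup\,\cond(V)\qquad\text{and}\qquad r(C)=\sup\,\|V^{-1}\| .$$
Both suprema run over the non-degenerate corepresentations with $\|V\|\le C$, and $\|V^{-1}\|=\infty$ if $V$ is not invertible. The corresponding functions for the dual are denoted by $\hat s$ and $\hat r$.
\end{notation}

Clearly $r\le s$. Taking direct sums, we see that $r(C)$ is finite if and only if all non-degenerate corepresentations of norm at most $C$ are invertible.

\section{Excessive elements and unitary generators}

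From now on, $j$ denotes a $^*$-antiautomorphism of $B(K)$, such as a transposition.

\begin{definition}
Let $c\ge1$. A positive element $x\in M\ovt B(K)$ is called left $c$-excessive if $(\de\ot\io)(x)\le c\,x_{23}$, and right $c$-excessive if $(\de\ot\io)(x)\le c\,x_{13}$.
\end{definition}

\begin{remark}\label{exc.rem}\rm
\begin{enumerate}
\item The order isomorphism $R\ot j$ turns any inequality between $(\de\ot\io)(x)$ and $x_{13}$ into the same inequality between $(\de\ot\io)(x')$ and $x'_{23}$, where $x'=(R\ot j)(x)$. We refer to this as symmetry.
\item If $x$ is $c$-excessive, then so is $x+\varepsilon1$ for $\varepsilon>0$.
\item If $V$ is a corepresentation with $\|V\|^2\le c$, then $V^*V$ is left $c$-excessive, because
\begin{equation}\label{exc.eq1}
(\de\ot\io)(V^*V)=V_{23}^*\,(V^*V)_{13}\,V_{23}.
\end{equation}
\item If $z$ is invertible and left $c$-excessive, then $W_z=z_{23}^{1/2}\,W_{12}\,z_{23}^{-1/2}$ is a non-degenerate corepresentation on $H\ot K$, and
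\begin{equation}\label{exc.eq2}
W_z^*W_z=z_{23}^{-1/2}\,(\de\ot\io)(z)\,z_{23}^{-1/2}\le c .
\end{equation}
\end{enumerate}
\end{remark}

The treatment of the projection in the next proof follows lemma 6.4 of \cite{KV1}. The last assertion is due to Brannan, Daws \& Samei (\cite{BDS}).

\begin{lemma}\label{range.lem}
The range of a corepresentation $V$ has closure $H\ot K_V$. Every isometric corepresentation is unitary.
\end{lemma}
\begin{demo}
Let $e$ be the range projection of $V$. Then $(\de\ot\io)(e)$ is the range projection of $V_{13}V_{23}$, so it is dominated by $e_{13}$. By symmetry, the projection $f=(R\ot j)(e)$ satisfies $W_{12}^*f_{23}W_{12}\le f_{23}$, that is, $f_{23}W_{12}(1-f_{23})=0$. Slicing the first leg gives $f(y\ot1)(1-f)=0$ for all $y\in\Mh$.

As $\Mh$ is self adjoint, $f$ commutes with $\Mh\ot1$. Hence $(\de\ot\io)(f)=f_{23}$, which forces $f\in1\ot B(K)$. So $e=1\ot p$ for a projection $p$. A projection $q$ satisfies $(1\ot q)V=V$ if and only if $q\,\pi_V(\om)=\pi_V(\om)$ for all $\om$. Therefore $p$ is the projection onto $K_V$.

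If $V$ is isometric, then $VV^*=1\ot p$. Applying $\de\ot\io$ gives $V(1\ot p)V^*=1\ot p=VV^*$, so $p=1$.
\end{demo}

The averaging below is that of Day and Dixmier, which is applied to invertible corepresentations in \cite{BDS}. Lemma \ref{range.lem} lets us replace invertibility by an upper estimate for $V^*V$.

\begin{proposition}\label{av.prop}
Let $m$ be an invariant mean, $V$ a corepresentation and $Q=(m\ot\io)(V^*V)$. Suppose that $V^*V\le k\,(1\ot Q)$ for some $k>0$. Then $\pi_V$ is similar to a $^*$-representation. If $V$ is non-degenerate, then $\cond(V)\le k^{1/2}\,\|V\|$.
\end{proposition}
\begin{demo}
Applying $m$ to the first leg of \eqref{exc.eq1} gives $V^*(1\ot Q)V=1\ot Q$. So the hypothesis says that $V^*(1\ot(kQ-1))V\ge0$, and lemma \ref{range.lem} yields
\begin{equation}\label{av.eq}
\|v\|\le k^{1/2}\,\|Q^{1/2}v\|\qquad(v\in K_V).
\end{equation}
There is an isometry $U$ on $H\ot[Q^{1/2}K]$ such that $U(1\ot Q^{1/2})=(1\ot Q^{1/2})V$. This relation shows that $U$ commutes with $M'\ot1$ and is a corepresentation. By lemma \ref{range.lem} it is unitary, so $\pi_U$ is a $^*$-representation. Consequently
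$$Q\,\pi_V(\om^*)=Q^{1/2}\pi_U(\om)^*Q^{1/2}=\pi_V(\om)^*\,Q\qquad(\om\in L^1_*).$$
Let $P$ be the projection onto $K_V^\perp$. Since $P\,\pi_V(\om)=0$ for all $\om$, we also have $(Q+P)\pi_V(\om^*)=\pi_V(\om)^*(Q+P)$. By \eqref{av.eq} and the bound $Q\le\|V\|^2$,
$$\|(1-P)v\|\le k^{1/2}\bigl(\|Q^{1/2}v\|+\|V\|\,\|Pv\|\bigr)\qquad(v\in K).$$
Thus $S=(Q+P)^{1/2}$ is invertible, and $S\pi_V(\cdot)S^{-1}$ is a $^*$-representation. In the non-degenerate case we have $P=0$, $k^{-1}\le Q\le\|V\|^2$ and $U=(1\ot S)V(1\ot S^{-1})$.
\end{demo}

\section{Transferring the problem to the dual}

The main tool of the paper attaches an excessive element on the dual to an excessive element on an amenable quantum group, with the same constant.

\begin{proposition}\label{dual.prop}
Let $m$ be an invariant mean and let $y\in M\ovt B(K)$ be invertible and right $c$-excessive. Define the positive invertible elements
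$$X=W_{12}\,y_{13}\,W_{12}^*\in M\ovt\Mh\ovt B(K),\qquad T=(m\ot\io\ot\io)(X)\in\Mh\ovt B(K).$$
Then the following hold.
\begin{enumerate}
\item $y\le c\,T$ as operators on $H\ot K$.
\item $T_{23}\le c\,X$.
\item $T_{13}\le c\,(\deh\ot\io)(T)$. In other words, $T^{-1}$ is right $c$-excessive for $(\Mh,\deh)$.
\end{enumerate}
\end{proposition}
\begin{demo}
1. The hypothesis $W_{12}^*y_{23}W_{12}\le c\,y_{13}$ means that $y_{23}\le c\,X$. Both sides belong to $M\ovt B(H\ot K)$, so we may apply $m$ to the first leg.

2. Because $W_{23}$ commutes with $y_{14}$,
$$(\de\ot\io\ot\io)(X)=W_{13}W_{23}\,(\de\ot\io)(y)_{124}\,W_{23}^*W_{13}^*\le c\,W_{13}\,y_{14}\,W_{13}^*=c\,X_{134}.$$
Apply $m$ to the second leg. By invariance, the left hand side becomes $1\ot T$. The right hand side becomes $c\,X$.

3. By statement 2, and because $W_{12}$ commutes with $T_{34}$,
$$(\io\ot\chi\deh\ot\io)(X)=W_{12}\,X_{134}\,W_{12}^*\ge c^{-1}\,W_{12}\,T_{34}\,W_{12}^*=c^{-1}\,T_{34}.$$
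Applying $m$ to the first leg gives $(\chi\deh\ot\io)(T)\ge c^{-1}T_{23}$. Now flip the first two legs.
\end{demo}

\begin{theorem}\label{dual.thm}
Let $(M,\de)$ be amenable. Then
$$s(C)\le C^3\,\hat r(C)^2\qquad(C\ge1).$$
If every non-degenerate corepresentation of $(\Mh,\deh)$ is invertible, then every completely bounded representation of $L^1$ is similar to a $^*$-representation, and so gives rise to a completely bounded representation of $\ahu$.
\end{theorem}
\begin{demo}
Put $c=C^2$ and $\kappa=\hat r(C)^2$. For both assertions we may assume that $\kappa$ is finite. If $z$ is invertible and left $c$-excessive for the dual, then \eqref{exc.eq2}, applied to the dual, shows that $z_{23}\le\kappa\,(\deh\ot\io)(z)$. By symmetry, $z_{13}\le\kappa\,(\deh\ot\io)(z)$ whenever $z$ is invertible and right $c$-excessive.

Let $y$, $X$, $T$ be as in proposition \ref{dual.prop} and take $z=T^{-1}$. After inverting and flipping, we get
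\begin{equation}\label{dual.eq}
W_{12}\,T_{13}\,W_{12}^*\le\kappa\,T_{23}.
\end{equation}
By statement 2 of that proposition, the right hand side is at most $c\kappa\,W_{12}y_{13}W_{12}^*$. Hence $T\le c\kappa\,y$. Combining this with statement 1 and \eqref{dual.eq},
$$X\le c\,W_{12}\,T_{13}\,W_{12}^*\le c\kappa\,T_{23}\le c^2\kappa^2\,y_{23}.$$
This says that $y_{13}\le c^2\kappa^2\,(\de\ot\io)(y)$. By symmetry, $x_{23}\le c^2\kappa^2\,(\de\ot\io)(x)$ for every invertible left $c$-excessive $x$. Applying $m$ to the first leg, we find that $x\le c^2\kappa^2\;1\ot(m\ot\io)(x)$.

Now let $V$ be a corepresentation with $\|V\|\le C$. Take $x=V^*V+\varepsilon1$ and let $\varepsilon\to0$. Then proposition \ref{av.prop} applies with $k=c^2\kappa^2$.
\end{demo}

\begin{corollary}
Suppose that $(M,\de)$ and its dual are both amenable. If all non-degenerate corepresentations of one of them are similar to unitary ones, then the same is true for the other.
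\end{corollary}

\begin{remark}\rm
The theorem also transports counterexamples. For $SU_q(2)$ with $0<q<1$, Khosravi \& Youn (\cite{KY}) prove that $s(C)=\infty$ for all $C>1$. Hence its dual, an amenable discrete quantum group, has non-degenerate corepresentations of norm arbitrarily close to 1 which are not even invertible.
\end{remark}

\section{The generator of a completely contractive representation}

No amenability is assumed in this section.

\begin{theorem}\label{con.thm}
For any locally compact quantum group $(M,\de)$, the following are equivalent.
\begin{enumerate}
\item Every non-degenerate completely contractive representation of $L^1$ has a unitary generator.
\item Every positive $y\in M$ with $\de(y)\le y\ot1$ is a scalar.
\end{enumerate}
\end{theorem}
\begin{demo}
Assume 1 and take $y$ as in 2. Then $z=1+R(y)$ is invertible and left $1$-excessive. The corepresentation $W_z$ of remark \ref{exc.rem} is a non-degenerate contraction, so it is unitary. By \eqref{exc.eq2}, $\de(z)=1\ot z$. Thus $z$ and $y$ are scalars.

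Assume 2 and let $V$ be a non-degenerate contractive corepresentation. Each slice $(\io\ot\om_v)(V^*V)$ is left $1$-excessive, hence a scalar by symmetry. So $V^*V=1\ot Q$ for some $Q\in B(K)$. Equation \eqref{exc.eq1} now gives $V^*(1\ot Q)V=1\ot Q=V^*V$. By lemma \ref{range.lem}, $V$ has dense range. Therefore $Q=1$ and $V$ is unitary.
\end{demo}

A group satisfies condition 2, but a semigroup usually does not. This points to the positive quantum $ax+b$ group, which quantizes a semigroup. It was studied by Ip (\cite{Ip}), following work of Woronowicz \& Zakrzewski; see also \cite{DSSV}. We use the following statement, which is contained in the case $\mathfrak{sl}_2$ of theorem A of De Commer, Janssens \& Malfait (\cite{DJM}).

\begin{quote}
There are a locally compact quantum group $(M,\de)$ and injective positive self adjoint operators $\mathbf E$, $\mathbf K$ affiliated with $M$ such that $\de(\mathbf E)$ is the form sum of $\mathbf E\ot1$ and $\mathbf K\ot\mathbf E$.
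\end{quote}

\begin{corollary}\label{con.cor}
The $L^1$-algebra of this quantum group has a non-degenerate completely contractive representation which is not a $^*$-representation. It can be chosen similar to the regular representation.
\end{corollary}
\begin{demo}
We have $\de(\mathbf E)\ge\mathbf E\ot1$ in the sense of forms, and equality fails because $\mathbf K\ot\mathbf E$ is injective. Hence $y=(1+\mathbf E)^{-1}$ satisfies $\de(y)\le y\ot1$ and $\de(y)\ne y\ot1$. With $z=1+R(y)$, equation \eqref{exc.eq2} shows that $(1\ot z^{1/2})W(1\ot z^{-1/2})$ is contractive and not unitary. Now apply theorem \ref{kus.thm}.
\end{demo}

\section{The similarity problem for the Fourier algebra}

In the rest of the paper, $G$ is an arbitrary locally compact group, and neighbourhoods are neighbourhoods of its unit $e$. Let $\lambda$ and $\rho$ be the left and right regular unitary representations on $L^2(G)$, and let $\beta_t=\lambda_t\rho_t$ be the conjugation representation.

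We take $M=\VN$ with $\de(\lambda_g)=\lambda_g\ot\lambda_g$. Then $W$ is the function $t\mapsto\lambda_t^*$ in $\VN\ovt L^\infty(G)$. The dual is $L^\infty(G)$ with $\deh(f)(s,t)=f(st)$. Identifying $\om$ with the function $g\mapsto\om(\lambda_g)$, we have $L^1=L^1_*=A(G)$. The involution is complex conjugation and $\ahu=C_0(G)$. We write $s_G$ for the function $s$.

A net of functions on $G$ is called {\em shrinking} if its supports are eventually contained in any given neighbourhood. If $(p_i)$ is a shrinking net of states in $A(G)$, then $\|u\,p_i-u(e)p_i\|\to0$ for all $u\in A(G)$ (Renaud, \cite{Ren}). So every weak$^*$ cluster point of $(p_i)$ is an invariant mean on $\VN$.

\begin{definition}
The group $G$ is QSIN (has quasi-small invariant neighbourhoods) if there is a shrinking net of unit vectors $\xi_i\in L^2(G)$ such that $\|\beta_t\xi_i-\xi_i\|\to0$ for every $t\in G$.
\end{definition}

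Passing to $|\xi_i|^2$ gives the usual formulation by asymptotically central approximate units in $L^1(G)$. Amenable groups and SIN groups are QSIN, and a connected group is QSIN only if it is amenable (see \cite{LR}, \cite{Sto}).

Since $\chi\de=\de$, left and right excessive elements coincide. They obey the following inequality of Harnack type.

\begin{proposition}\label{four.prop}
There is an invariant mean $m'$ on $\VN$ such that every $c$-excessive $x\in\VN\ovt B(K)$ satisfies
$$x\le c^2\;1\ot(m'\ot\io)(x).$$
If $G$ is QSIN, $m'$ can be chosen so that this holds with $c$ in place of $c^2$.
\end{proposition}
\begin{demo}
Let $m$ be the weak$^*$ limit of a shrinking net of states $(p_i)$. For a compactly supported probability density $a$ on $G$, put
$$\Phi_a(z)=\int a(t)\,\lambda_t^*z\lambda_t\,dt\quad(z\in\VN),\qquad m_a=m\circ\Phi_a .$$
We have $(p_i\circ\Phi_a)(\lambda_g)=\int a(t)\,p_i(t^{-1}gt)\,dt$. Because $a$ has compact support, this net is again shrinking. So $m_a$ is an invariant mean.

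By adding $\varepsilon1$, we may assume that $x$ is invertible. Apply proposition \ref{dual.prop} to $y=x$. It gives $T\in L^\infty(G)\ovt B(K)$ with $x\le c\,T$, and by the definition of $T$,
\begin{equation}\label{four.eq}
(a\ot\io)(T)=(m_a\ot\io)(x).
\end{equation}
Take $v\in K$ and put $f=(\io\ot\om_v)(T)$. By statement 3 of that proposition, $f(s)\le c\,f(st)$ for locally almost all $(s,t)$. The map $(s,t)\mapsto(s,st)$ preserves Haar measure, so $f(s)\le c\,f(t)$ for locally almost all $(s,t)$. Hence $f\le c\int af$. Testing on simple functions in $L^2(G,K)$, we conclude that $T\le c\;1\ot(a\ot\io)(T)$. This proves the first assertion, with $m'=m_a$ for any fixed $a$.

If $G$ is QSIN, take $p_i=\om_{\xi_i}$ along a suitable subnet. Then $m(\lambda_t^*\cdot\lambda_t)=m$ for all $t$. The function $t\mapsto\lambda_t^*\Phi_b(z)\lambda_t$ is norm continuous for every density $b$, so $m\circ\Phi_a\circ\Phi_b=m_b$. When $b$ runs through an approximate unit, $\Phi_a\circ\Phi_b=\Phi_{b*a}$ tends to $\Phi_a$ in norm. Thus $m_a=\lim_bm_b$ does not depend on $a$. By \eqref{four.eq}, $T=1\ot(m_a\ot\io)(x)$, and the second assertion follows from $x\le c\,T$.
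\end{demo}

\begin{theorem}\label{four.thm}
Let $G$ be any locally compact group. Every completely bounded representation of $A(G)$ on a Hilbert space is similar to a $^*$-representation. Moreover, $s_G(C)\le C^3$ for all $C\ge1$, and $s_G(C)\le C^2$ if $G$ is QSIN. In particular, every non-degenerate completely contractive representation of $A(G)$ is a $^*$-representation.
\end{theorem}
\begin{demo}
Let $\|V\|\le C$ and apply proposition \ref{four.prop} to $x=V^*V$, with $c=C^2$. Then proposition \ref{av.prop} applies with $k=C^4$, and with $k=C^2$ in the QSIN case. If $C=1$ and $V$ is non-degenerate, we get $\|V^{-1}\|\le\cond(V)=1$, so $V$ is unitary.
\end{demo}

The exponent 2 for QSIN groups is due to Lee, Samei \& Spronk (\cite{LSS}).

\section{The optimal similarity bound}

Neither estimate in theorem \ref{four.thm} can be improved for any infinite group or any value of $C$.

\begin{theorem}\label{opt.thm}
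Let $G$ be an infinite locally compact group and $C\ge1$. Then $s_G(C)=C^2$ if $G$ is QSIN, and $s_G(C)=C^3$ if it is not.
\end{theorem}

We first show that a better estimate would force continuous functions to factor in a particular way. The first two lemmas adapt Pisier's method from \cite{Pis1}, which is also used in \cite{LSS}. The new step is proposition \ref{qsin.prop}, which recovers the QSIN property from the factorization.

\begin{lemma}\label{int.lem}
We have $s_G(C^n)\le s_G(C)^n$ for all $C\ge1$ and all integers $n\ge1$.
\end{lemma}
\begin{demo}
Let $V$ be non-degenerate with $\|V\|\le C^n$. By theorem \ref{four.thm} and polar decomposition, $V=(1\ot S^{-1})U(1\ot S)$ with $U$ unitary and $S$ positive. By the three lines theorem, the corepresentation $(1\ot S^{-1/n})U(1\ot S^{1/n})$ has norm at most $C$. Hence
$$\cond(V)\le\bigl(\|S\|\,\|S^{-1}\|\bigr)^{1-1/n}\,s_G(C).$$
Now let $\|S\|\,\|S^{-1}\|$ tend to $\cond(V)$.
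\end{demo}

\begin{notation}\rm
Let $\cB_1$ and $\cB_2$ be the sets of functions on $G$ of the respective forms
$$g\mapsto\langle\sigma_g\zeta,\xi\rangle\qquad\text{and}\qquad g\mapsto\langle\sigma_g\,T\,\sigma_g\zeta,\xi\rangle ,$$
where $\sigma$ is a continuous unitary representation of $G$ and $\|\xi\|,\|\zeta\|,\|T\|\le1$. For $d\in\{1,2\}$, we say that $G$ has property $(F_d)$ if there is a $k>0$ such that, for every compact $L\subseteq G$, the unit ball of $C(L)$ is contained in $k\,\cB_d|_L$.
\end{notation}

Direct sums show that $\cB_d$ is closed under series $\sum c_n\phi_n$ with $\sum|c_n|\le1$. Also $1\in\cB_1\subseteq\cB_2$. For the inclusion, add a trivial summand to $\sigma$ and let $T$ map its unit vector to $\zeta$.

\begin{lemma}\label{fac.lem}
Let $d\in\{1,2\}$. If $s_G(C)<C^{d+1}-C^d$ for some $C>1$, then $G$ has property $(F_d)$.
\end{lemma}
\begin{demo}
Let $\cT$ be the universal unital operator algebra of the operator space $E=A(G)$. We use the following facts from chapter 6 of \cite{Pis2}. The algebra $\cT$ is a completion of $\bigoplus_{n\ge0}E^{\ot n}$ which contains $E$ completely isometrically. Complete contractions on $E$ extend to contractive unital homomorphisms on $\cT$. The norm induced on $E^{\ot n}$ is the Haagerup norm, and the projection onto $E^{\ot n}$ is contractive.

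Fix a non-empty compact set $L$. Let $q:\cT\to C(L)$ be the unital homomorphism extending $u\mapsto C^{-1}u|_L$. It has norm at most $C^{-n}$ on $E^{\ot n}$. By \cite{BRS}, $\cT/\ker q$ is completely isometrically a unital subalgebra of some $B(K)$. Define $\pi(u)=Cu+\ker q$ for $u\in A(G)$. This map is multiplicative, because $q$ is injective on the quotient. It satisfies $\|\pi\|_{cb}\le C$. It is non-degenerate, because $\pi(u)=1$ when $u=1$ on $L$. Writing $s=s_G(C)$, we therefore have $\|\pi(u)\|\le s\,\|u\|_\infty$.

Take $f$ in the unit ball of $C(L)$ and $\varepsilon>0$. Since $A(G)$ is dense in $C_0(G)$, the last estimate provides a finite sum $t=\sum t_n$ with $t_n\in E^{\ot n}$, $\|t\|<s$ and $\|f-q(t)\|<\varepsilon$. Each $t_n$ has norm less than $s$, so
$$\Bigl\|f-\sum_{n\le d}q(t_n)\Bigr\|\le\varepsilon+s\sum_{n>d}C^{-n}=\varepsilon+\frac{s}{C^{d+1}-C^d}=:\theta .$$
Fix $\varepsilon$ so that $\theta<1$.

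A matrix over $A(G)$ of norm at most 1 is a normal complete contraction from $\VN$ to a space of matrices. By Wittstock's factorization theorem, it has the form $g\mapsto a\,\sigma_g\,b$, with $\sigma$ a multiple of $\lambda$ and $a$, $b$ contractions. By the definition of the Haagerup norm, $t_2/s$ is the product of such a row and such a column. So $q(t_2)\in s\,\cB_2|_L$. Clearly $q(t_0),q(t_1)\in s\,\cB_1|_L$.

Thus $f$ lies within $\theta$ of $3s\,\cB_d|_L$. Repeating the argument on the remainder and summing the geometric series gives $(F_d)$ with $k=3s/(1-\theta)$.
\end{demo}

The next lemma says that a bounded right convolution operator can spread out any sufficiently concentrated vector.

\begin{lemma}\label{rand.lem}
Let $b\in C_c(G)$ with $b\ge0$ and $\|b\|_2=1$. There is a neighbourhood $O$ such that, for every unit vector $\eta\in L^2(G)$ supported in $O$, there is an $x\in\VN'$ with
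$$\|x\|\le6\qquad\text{and}\qquad\int|x\eta|\,b>\tfrac14 .$$
\end{lemma}
\begin{demo}
We have $\int|\rho_t^*\eta|^2\,b(t)^2\,dt=|\eta|^2*b^2$ in $L^1(G)$. If $O$ is small enough, this lies at distance less than $\frac12$ from $b^2$ for all such $\eta$. So there is a finite convex combination $w^2=\sum_lp_l\,|\rho_{t_l}^*\eta|^2$, with $w\ge0$, such that $\|w^2-b^2\|_1\le\frac12$. Then $\|w-b\|_2^2\le\frac12$, and so $\int wb\ge\frac34$.

Let the $\varepsilon_l$ be independent and uniformly distributed on $\{\pm1,\pm i\}$, and put $z=\sum_l\varepsilon_l\,p_l^{1/2}\rho_{t_l}^*$. Expanding the products gives
$$\Ex\,|z\eta|^2=w^2,\qquad\Ex\,|z\eta|^4\le2w^4,\qquad\Ex\,(z^*z)^2=\Bigl(2-\sum_lp_l^2\Bigr)1 ,$$
where the first two relations hold pointwise. By H\"older's inequality, $\Ex\,|z\eta|\ge w/\sqrt2$. Put $x=z\,1_{[0,6]}(|z|)$. Then $\|x\|\le6$ and $\|(z-x)\eta\|\le\frac16\|z^*z\eta\|$. Therefore
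$$\Ex\int|x\eta|\,b\ \ge\ \frac{3}{4\sqrt2}-\frac{\sqrt2}{6}\ >\ \frac14 ,$$
and some choice of the $\varepsilon_l$ works.
\end{demo}

Recall that a normal state $\om$ on a von Neumann algebra in standard form is implemented by a unique vector $\xi_\om$ in the positive cone, and that
\begin{equation}\label{ps.eq}
\|\xi_\om-\xi_{\om'}\|^2\le\|\om-\om'\| .
\end{equation}
If $u$ is a unitary in the algebra, the vector of $\om(u^*\cdot u)$ is $uJuJ\,\xi_\om$ (see \cite{Haa1}). For $\VN$ acting on $L^2(G)$, we have $\lambda_tJ\lambda_tJ=\beta_t$.

Passing from a state to its vector $\xi_\om$ does not preserve supports. The following lemma is a sufficient substitute.

\begin{lemma}\label{conc.lem}
For every open neighbourhood $O'$ and every $\varepsilon>0$, there is a neighbourhood $O$ with the following property. Let $\cH$ be a Hilbert space, $\Xi\in\cH\ot L^2(G)=L^2(G,\cH)$ a unit vector supported in $O$, and $\om$ the state $z\mapsto\langle(1\ot z)\Xi,\Xi\rangle$ on $\VN$. Then $\int_{G\setminus O'}|\xi_\om|^2\le\varepsilon$.
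\end{lemma}
\begin{demo}
Choose a real unit vector $a\in L^2(G)$ such that $\lambda_ga\perp a$ for $g\notin O'$. Apply the Gaussian construction to the real regular representation. It provides an abelian von Neumann algebra $B$ on $L^2(B)$ with a cyclic and separating unit vector $\Omega$. It also provides a continuous unitary representation $v$ of $G$ which fixes $\Omega$ and implements an action $\alpha$ on $B$, and a unitary $u\in B$ such that
$$D(g)^2:=\|(\alpha_g(u)-u)\Omega\|^2=2-2\exp\bigl(-\tfrac12\|\lambda_ga-a\|^2\bigr).$$
The function $D\ge0$ is continuous, vanishes at $e$ and exceeds 1 outside $O'$. Choose $O$ such that $D\le\varepsilon/2$ on $O$.

Let $N$ be the crossed product, generated on $L^2(G,L^2(B))$ by $B\ot1$ and the unitaries $v_g\ot\lambda_g$. It is in standard form (\cite{Haa2}), with
$$(JF)(g)=\delta_G(g)^{-1/2}\,v_g\overline{F(g^{-1})},$$
where $\delta_G$ is the modular function. Its positive cone contains $\Omega\ot\xi_\om$. Indeed, the cone of $\VN$ is the closure of the vectors $\lambda(h)Jh$ with $h\in C_c(G)$, and $\Omega\ot h$ belongs to the left Hilbert algebra of $N$. The formula for $J$ shows that $uJuJ$ is multiplication by the function $g\mapsto u\,\alpha_g(u^*)$.

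The vectors $\Omega\ot\xi_\om$ and $\Omega\ot\Xi$, the latter in the amplification of $N$ by $\cH$, define the same state $\tilde\om$ on $N$. Both give the value $\langle y\Omega,\Omega\rangle\,\om(\lambda_g)$ on $yv_g\ot\lambda_g$ for $y\in B$. We use \eqref{ps.eq} for the first vector and the elementary bound on differences of vector states for the second:
\begin{align*}
\int D^2\,|\xi_\om|^2&=\|(uJuJ-1)(\Omega\ot\xi_\om)\|^2\le\|\tilde\om(u^*\cdot u)-\tilde\om\|\\
&\le2\,\|(uJuJ-1)(\Omega\ot\Xi)\|\le2\sup_OD\le\varepsilon .
\end{align*}
As $D>1$ outside $O'$, the lemma follows.
\end{demo}

\begin{proposition}\label{qsin.prop}
A locally compact group with property $(F_2)$ is QSIN.
\end{proposition}
\begin{demo}
Let $k\ge1$ be a constant for $(F_2)$ and put $\gamma=1/(24k)$. In the first two steps we fix a non-empty finite set $F\subseteq G$ and a neighbourhood $O$.

\medskip

1. Choose $b\in C_c(G)$ with $b\ge0$ and $\|b\|_2=1$ such that the supports of the $\lambda_sb$, $s\in F$, are disjoint. Let $L$ be their union. Applying lemma \ref{rand.lem} to each $\lambda_sb$, we find one unit vector $\eta$ supported in $O$ and elements $x_s\in\VN'$ with $\|x_s\|\le6$ and $\int|x_s\eta|\,\lambda_sb>\frac14$. Since the supports are disjoint, there is a single $f$ in the unit ball of $C(L)$ such that
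$$\Bigl|\int f\,(\lambda_sb)\,\overline{x_s\eta}\,\Bigr|>\tfrac14\qquad(s\in F).$$
By $(F_2)$, we have $f(g)=k\,\langle\sigma_gT\sigma_g\zeta,\xi\rangle$ on $L$. Here $\sigma$ acts on a Hilbert space $\cH$ and $\|T\|\le1$. After rescaling $T$, we may take $\xi$ and $\zeta$ to be unit vectors.

Define the unitary $Y$ on $L^2(G,\cH)$ by $(Y\Psi)(g)=\sigma_g\Psi(g)$. Then
$$Y(1\ot\lambda_s)Y^*=\sigma_s\ot\lambda_s\qquad\text{and}\qquad Y^*(1\ot\rho_t)Y=\sigma_t\ot\rho_t .$$
By the second relation, the operator $X_s=\frac16\,Y^*(1\ot x_s^*)Y\,(T\sigma_s\ot1)$ is a contraction which commutes with $1\ot\VN$. Put $\Xi=Y^*(\xi\ot\eta)$ and $\Theta=Y(\zeta\ot b)$. By the first relation,
$$\int f\,(\lambda_sb)\,\overline{x_s\eta}
=k\,\bigl\langle(T\ot1)Y(\zeta\ot\lambda_sb),\,Y^*(\xi\ot x_s\eta)\bigr\rangle
=6k\,\langle X_s(1\ot\lambda_s)\Theta,\Xi\rangle .$$
Hence $|\langle X_s(1\ot\lambda_s)\Theta,\Xi\rangle|\ge\gamma$ for all $s\in F$.

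\medskip

2. Let $\om$ and $\theta$ be the states on $\VN$ defined by $\Xi$ and $\Theta$. Fix $s\in F$. The vector $(1\ot\lambda_s)\Theta$ defines the state $\theta_s=\theta(\lambda_s^*\cdot\lambda_s)$. Given a projection $p\in\VN$, write $\om(p)=\cos^2\phi$ and $\theta_s(p)=\cos^2\psi$ with $\phi,\psi\in[0,\frac\pi2]$. Since $X_s$ commutes with $1\ot p$, step 1 gives
$$\gamma\le\cos\phi\cos\psi+\sin\phi\sin\psi=\cos(\phi-\psi).$$
So $|\om(p)-\theta_s(p)|\le|\sin(\phi-\psi)|\le(1-\gamma^2)^{1/2}$. Taking the supremum over $p$, we get $\|\om-\theta_s\|\le2(1-\gamma^2)^{1/2}\le2-\gamma^2$. Now \eqref{ps.eq} implies that
\begin{equation}\label{qsin.eq}
\langle\beta_s\xi_\theta,\xi_\om\rangle\ge\gamma^2/2\qquad(s\in F).
\end{equation}

\medskip

3. Direct the pairs $i=(F,O)$ by increasing $F$ and decreasing $O$. Let $\cK$ be the ultrapower of $L^2(G)$ along an ultrafilter containing all tails. The group $G$, regarded as discrete, acts unitarily on $\cK$ through $\beta$. Let $\cK_e$ consist of the classes of bounded families $(\eta_i)$ such that $\lim_i\|1_{G\setminus O'}\,\eta_i\|=0$ for every open neighbourhood $O'$. This is a closed $\beta$-invariant subspace.

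The vectors $\xi_\om$ and $\xi_\theta$ of step 2 define unit vectors $\xi_1$ and $\xi_2$ in $\cK$. Because $\Xi$ is supported in $O$, lemma \ref{conc.lem} shows that $\xi_1\in\cK_e$. By \eqref{qsin.eq}, $\langle\beta_s\xi_2,\xi_1\rangle\ge\gamma^2/2$ for every $s\in G$.

The element $\xi_0$ of minimal norm in the closed convex hull of the orbit of $\xi_2$ is invariant and satisfies $\langle\xi_0,\xi_1\rangle\ge\gamma^2/2$. So its projection onto $\cK_e$ is a non-zero invariant vector. Take a family which represents this vector, cut its members down to a given neighbourhood and normalize them. This yields unit vectors supported in that neighbourhood which are almost invariant under any given finite subset of $G$. Thus $G$ is QSIN.
\end{demo}

\noindent{\bf Proof of theorem \ref{opt.thm} :}\ \
Put $d=1$ if $G$ is QSIN and $d=2$ otherwise. By theorem \ref{four.thm}, $s_G(C)\le C^{d+1}$, and we may assume that $C>1$.

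We claim that $(F_d)$ fails. For $d=2$ this is proposition \ref{qsin.prop}. Property $(F_1)$ would imply that $\|a\|_1\le k\,\|a\|_{C^*(G)}$ for all $a\in C_c(G)$, so that $C^*(G)$ is isomorphic to the weakly sequentially complete space $L^1(G)$. This is impossible for infinite $G$, because an infinite dimensional C$^*$-algebra contains a copy of $c_0$.

Lemmas \ref{int.lem} and \ref{fac.lem} now give, for every $n\ge1$,
$$s_G(C)^n\ge s_G(C^n)\ge C^{n(d+1)}\,(1-C^{-n}).$$
Taking $n$-th roots and letting $n\to\infty$, we obtain $s_G(C)\ge C^{d+1}$.
\hfill\rule{2mm}{2mm}

\end{document}
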